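\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Bun}{Bun}
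\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Gaiotto vectors with matter]{Gaiotto vectors with matter and the AGT correspondence for simply-laced groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an AGT correspondence for four-dimensional $\mathcal N=2$ theories with a simple simply-laced gauge group and hypermultiplets in any representation allowed by the conformal bound. The instanton partition function, defined by the Dirac index bundle on the moduli space of framed bundles, is the pairing of two vectors in Verma modules of the principal $\mathcal W$-algebra. If a representation has index at most $h-2$, where $h$ is the Coxeter number, its vector is characterized by a finite system of Ward identities and by its one-instanton term. These identities form an Airy structure, so topological recursion computes the vector. This applies to the $\mathbf{27}$ of $E_6$, the $\mathbf{56}$ of $E_7$, the spinors of $\mathrm{Spin}(10)$ and $\mathrm{Spin}(12)$, and the antisymmetric tensor of $\mathrm{SU}(N)$.
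\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Alday, Gaiotto and Tachikawa (AGT) \cite{AGT} discovered that Nekrasov's instanton partition functions \cite{Nek} can be written as conformal blocks. A gauge theory is specified by a group $G$ and a representation $R$, called the matter, and what is known about the correspondence depends on both. For unitary groups with fundamental matter it is a theorem \cite{SV,MO,Neg}. For simply-laced $G$ and $R=0$, Braverman, Finkelberg and Nakajima \cite{BFN} proved that the partition function is the norm of a Whittaker vector of the principal $\mathcal W$-algebra, as predicted in \cite{Gai,KMST}. Borot, Bouchard, Chidambaram and Creutzig \cite{BBCC} identified this Gaiotto vector, in type $A$ and at the self-dual level in type $D$, with the partition function of an Airy structure. They proposed to look for more general ``Whittaker-like'' vectors in the same way.

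The general case with matter presents a difficulty on each side. In the unitary case the matter is the Euler class of a tautological bundle on a symplectic resolution of the instanton moduli space. In types $D$ and $E$ this resolution is not available, and in type $E$ there is no ADHM construction either. On the algebraic side one has to find the vector which replaces the Whittaker vector. For $\mathrm{SU}(N)$ with fundamental matter it is one of the generalized Whittaker states of Kanno and Taki \cite{KT,MRZ}, who left the extension to other groups as an open problem. The physics literature contains low-rank checks for orthogonal and symplectic groups \cite{HKS}, and computations for general $(G,R)$ based on conjectural blow-up equations \cite{KKLLS}.

In this article we construct Gaiotto vectors for all simply-laced groups and all representations, and we prove that their pairings are instanton partition functions. The construction is uniform. To add matter, we evaluate its one-loop determinant on the zero modes of the $\mathcal W$-algebra, apply the resulting operator to the pure Gaiotto vector, and remove the negative powers of the masses.

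\subsection{Main results and outline}

Let $G$ be simple, simply connected and simply-laced, of rank $\ell\geq2$ and Coxeter number $h$. The case $G=\mathrm{SL}_2$ with fundamental matter is classical \cite{HJS}. We write $I(R)$ for the Dynkin index, which is $1$ for the fundamental representation of $\mathrm{SL}_N$ and $2h$ for the adjoint representation. Let $\sW^1,\dots,\sW^\ell$ be generators of the $\mathcal W$-algebra at generic level, of weights $\Delta_1,\dots,\Delta_\ell$. A \emph{Ward system of order $k$} is a system of equations
\begin{equation}\label{eq:ward}
\sW^i_n\,\psi=\sum_{d\geq n}\Lambda^d\,\sY^i_{n,d}\,\psi,\qquad 1\leq i\leq\ell,\quad n\geq1,
\end{equation}
for a vector $\psi=1+\Lambda\psi_1+\Lambda^2\psi_2+\cdots$ in the Verma module with generic highest weight $a$. Here $\sY^i_{n,d}$ is a polynomial of weight $\Delta_i-dk$ in the non-positive modes, the masses and $\hbar^{1/2}$. The system does not depend on $a$. For $k>0$ the right-hand side is a finite sum and vanishes for $n>\Delta_i/k$, so $\psi$ is an irregular vector of slope at most $1/k$. The pure Gaiotto vector $\GG$ solves a system of order $h$.

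\begin{thm}\label{thm:main}
Let $R$ and $R'$ be representations of $G$ of index at most $h-2$.
\begin{enumerate}
\item There is exactly one vector $\GG_R$ which solves a Ward system of order $h-I(R)$ and satisfies the one-instanton condition \eqref{eq:one}.
\item This Ward system is an Airy structure, and $\GG_R$ is its partition function.
\item The instanton partition function with matter $R\oplus R'$ is
\[
Z_{R\oplus R'}(a;\q=\Lambda^2)=\big\langle\GG_{R'^*}(-a),\,\GG_R(a)\big\rangle .
\]
\end{enumerate}
\end{thm}

Condition \eqref{eq:one} prescribes the residues of $\psi_1$ by an explicit product over the weights of $R$. By part (1), a candidate for a Gaiotto vector with matter is correct to all orders once it solves a Ward system of the right order and is correct at first order.

We also treat the full range $I(R)+I(R')\leq2h$. The vectors $\GG_R$ exist for every $R$, and the identity in (3) holds as stated if $I(R)+I(R')\leq 2h-3$. In the remaining cases it holds up to a factor independent of $a$ and, for conformal theories, a change of the coupling constant (Theorem~\ref{thm:AGT}). This includes $E_6$ with four flavours and $E_7$ with three flavours.

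In Section~\ref{sec:prelim} we define the partition function and recall the necessary facts about $\mathcal W$-algebras and Airy structures. In Section~\ref{sec:geom} we compute the residues of the partition function in the Coulomb parameter $a$ (Theorem~\ref{thm:geom}). In Section~\ref{sec:ward} we study solutions of Ward systems and their residues. In Section~\ref{sec:matter} we construct $\GG_R$ (Theorem~\ref{thm:exist}), characterize it (Theorem~\ref{thm:rigid}), and prove the correspondence.

Several ingredients have earlier sources. The comparison of residues goes back to Zamolodchikov's recursion \cite{Zam} and to the proofs of AGT relations for $\mathrm{SU}(2)$ in \cite{FL,HJS}. For $\mathrm{SU}(N)$, residue formulas of the kind in Theorem~\ref{thm:geom} are due to Poghossian \cite{Pog} and to Sysoeva and Bykov \cite{SB}, and they resemble Givental's recursion for $J$-functions \cite{Giv}. Our gluing lemma is a variant of the factorization property of \cite{BFG}. Viewing heavy matter as a deformation of the pure theory by chiral observables is a familiar idea in physics, compare \cite{LMN}. The change of coupling in conformal theories was observed in \cite{HKS}. We use the theorem of \cite{BFN} as an input. To our knowledge, the construction of $\GG_R$ and its characterization are new.

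We do not treat non-simply-laced groups or half-hypermultiplets. When $I(R)\geq h$ our Ward identities are infinite series in $\Lambda$, and we do not prove that they sum to the Ward identities of a three-point block.

\subsection{Notational conventions}

Let $\h$ be a Cartan subalgebra, $\Phi$ the root system and $\mathfrak W$ the Weyl group. We identify $\h$ with $\h^*$ by the form $(\cdot,\cdot)$ for which roots have square length $2$. The basic invariants $P_i\in\C[\h]^{\mathfrak W}$ have degrees $2=\Delta_1<\Delta_2\leq\dots\leq\Delta_\ell=h$. We decompose $R=\bigoplus_jR_j$ into non-trivial irreducible representations and give $R_j$ a mass $m_j$. Weights $w$ of a representation are counted with multiplicity, so that $I(R)=\frac12\sum_w(w,\alpha)^2$ for any root $\alpha$. We put $\e_+=\e_1+\e_2$ and $\hbar=-\e_1\e_2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Instanton moduli spaces with matter}

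\subsubsection{Uhlenbeck spaces}
Let $X=\PP^1\times\PP^1$, with coordinates $(y_1,y_2)$ and lines at infinity $D_i=\{y_i=\infty\}$. Let $\Bun^d$ be the moduli space of $G$-bundles on $X$ with instanton number $d$, framed along $D_1\cup D_2$. It is smooth of dimension $2hd$, and it is also the space of framed bundles on $\PP^2$.

Fix an embedding $G\subset\mathrm{SL}_N$, of index $I_0$. As a model for the Uhlenbeck space we take the closure $\cU^d$ of $\Bun^d$ in the affine ADHM variety of rank $N$ and charge $I_0d$. By \cite{BFG}, its points are the pairs $(E,C)$ with $E\in\Bun^{d'}$ and $C$ an effective cycle of degree $d-d'$ on $\A^2$. In particular the complement of $\Bun^d$ has codimension $2h-2\geq2$. We denote by $o$ the point given by the trivial bundle and the cycle $d\cdot0$.

The torus $T=T_G\times(\C^*)^2$ acts on $\cU^d$, and the diagonal $\C^*$ contracts $\cU^d$ to $o$. We use coordinates $(a,\e_1,\e_2)$ on the Lie algebra of $T$. The function $y_i$ has weight $\e_i$, and a framing vector of weight $w$ in an associated bundle has weight $(w,a)$. A weight $u$ contributes $e^{-\tau u}$ to a character, and we put $q_i=e^{-\tau\e_i}$.

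\subsubsection{The instanton partition function}
The spaces $H^1(X,E_{R_j}(-D_1-D_2))$ form a vector bundle $V_j$ of rank $I(R_j)d$ on $\Bun^d$, the Dirac index bundle. The other cohomology groups vanish. Let $V$ be the direct sum of the $V_j$, with the weights of $V_j$ shifted by $m_j+\e_+/2$. Let $\cF^d$ be the direct image on $\cU^d$ of the exterior algebra $\bigwedge^\bullet V$. It is a $\mathbb Z/2$-graded coherent sheaf, because the boundary has codimension at least $2$. Put
\[
\beta=2h-I(R),\qquad \cZ=\sum_{d\geq0}(\tau^\beta\q)^d\,\ch\Gamma(\cU^d,\cF^d),
\]
where $\ch$ is the supercharacter. Each coefficient is a rational function of the exponentiated parameters, which we expand as a Laurent series in $\tau$.

\begin{defin}
For $\beta\geq0$, the \emph{instanton partition function} is $Z_R=\exp\big([\tau^0]\log\cZ\big)$.
\end{defin}

We will see that $Z_R=\lim_{\tau\to0}\cZ$ if $\beta\geq2$. For $R=0$ this is the usual series $Z_0=\sum_d\q^d\int_{\cU^d}1$. In general $\bigwedge^\bullet V$ is the $K$-theoretic Euler class of the dual of $V$, so $Z_R$ gives a meaning to the integrals of Euler classes in \cite{Nek}. No choice of compactification is involved, since $\Gamma(\cU^d,\cF^d)=\Gamma(\Bun^d,\bigwedge^\bullet V)$.

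\subsubsection{Resonances}
A \emph{resonance} is a triple $\nu=(\alpha,r,s)$ with $\alpha\in\Phi$ and $r,s\in\mathbb Z_{>0}$. Its \emph{level} is $|\nu|=rs$. We set
\[
L_\nu=(\alpha,a)-r\e_1-s\e_2,\qquad \Pi_\nu=\{L_\nu=0\},\qquad a_\nu=a-s\e_2\alpha,
\]
and $\Res_\nu f=(L_\nu f)|_{\Pi_\nu}$. Distinct resonances give distinct hyperplanes. On $\Pi_\nu$ we have $(\alpha,a_\nu)=r\e_1-s\e_2$, so $a_\nu$ lies on no resonance hyperplane if $a\in\Pi_\nu$ is generic. Define
\begin{equation}\label{eq:chi}
\chi_R(a)=\sum_j\sum_{w\text{ weight of }R_j}\frac{e^{-\tau(m_j+(w,a)+\e_+/2)}}{(1-q_1)(1-q_2)} .
\end{equation}
By Lemma~\ref{lem:fixed} below, on $\Pi_\nu$ the difference $\chi_R(a)-\chi_R(a_\nu)$ is a sum of $I(R)rs$ exponentials $e^{-\tau u}$. We let $e_\nu=e^R_\nu$ be the product of these weights $u$. If the $R_j$ are minuscule, then
\begin{equation}\label{eq:enu}
e_\nu=\prod_j\ \prod_{\substack{w\text{ weight of }R_j\\(w,\alpha)=-1}}\ \prod_{p=0}^{r-1}\prod_{p'=0}^{s-1}\Big(m_j+(w,a)+\tfrac{\e_+}2+p\e_1+p'\e_2\Big).
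\end{equation}

\subsection{$\mathcal W$-algebras}\label{sec:W}

\subsubsection{Free fields}
Whenever we deal with the $\mathcal W$-algebra, we fix a transcendental shifted level $\kappa$ and put
\[
\e_1=\kappa^{-1/2}t,\qquad\e_2=-\kappa^{1/2}t,\qquad\hbar=t^2 .
\]
The $\h$-valued Heisenberg field $\sJ(z)=\sum_n\sJ_nz^{-n}$ acts on the Fock space $\sF=\C[a,t][x^j_n:1\leq j\leq\ell,\ n\geq1]$. In an orthonormal basis of $\h$,
\[
\sJ_0=a,\qquad\sJ^j_{-n}=x^j_n,\qquad\sJ^j_n=\hbar n\,\partial/\partial x^j_n\qquad(n\geq1).
\]
We use two gradings. The variable $x^j_n$ has \emph{level} $n$. The variables $a$, $t$, $x^j_n$ and the masses have \emph{weight} $1$. Let $p(d)$ be the number of monomials in $x$ of level $d$.

We use the following standard facts on the Miura realization of the principal $\mathcal W$-algebra; see \cite[Chapter 15]{FBZ}, \cite{Ara} and \cite[Appendix B]{BFN}. We have multiplied fields by powers of $z$ and shifted the zero mode by the Weyl vector.
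\begin{enumerate}
\item[(W1)] The algebra is freely generated by quasi-primary fields $\sW^i(z)=\sum_n\sW^i_nz^{-n}$. They are normally ordered differential polynomials in $\sJ$ over $\C[t]$, of weight $\Delta_i$, and congruent to $P_i(\sJ(z))$ modulo $t$.
\item[(W2)] For each simple root $\alpha$, they can be expressed through the components of $\sJ$ orthogonal to $\alpha$ and the Virasoro field $\frac14{:}(\alpha,\sJ)^2{:}+\frac{\e_+}2z\partial_z(\alpha,\sJ)$.
\item[(W3)] Order the modes $\sW^i_n$ by $n$ and then by $i$. Let $\cA$ be the span of the possibly infinite $\C[t]$-linear combinations of ordered monomials which are homogeneous for both gradings. Then $\cA$ is an algebra and $[\cA,\cA]\subset\hbar\cA$.
\item[(W4)] The polynomials $\sW^i_0\cdot1$ are Weyl invariant, and congruent to $P_i(a)$ modulo $t$.
\end{enumerate}

\subsubsection{Verma modules}
Let $\sM=\cA\cdot1\subset\sF$. Modulo $t$, the ordered monomials in non-positive modes act on $1$ as monomials in the Taylor coefficients of the series $P_i(a+\sum_nx_nz^n)$. These coefficients are algebraically independent, because the Jacobian of the $P_i$ is non-zero. Hence every element of $\sM$ is $\sY\cdot1$ for a unique ordered polynomial $\sY$ in non-positive modes. Moreover $\sM$ is free over $\C[\h]^{\mathfrak W}[t]$, with the ordered monomials in negative modes as a basis. We call it the PBW basis.

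Let $\cO$ be the ring of functions which are polynomial in the masses, rational in $(a,t)$, and regular at the generic point of $\{t=0\}$. The same independence gives
\begin{equation}\label{eq:sat}
\sM[m][t^{-1}]\cap\cO[x]=\sM[m].
\end{equation}

Specializing $a$ and $t\neq0$ gives the Verma module $\sM(a)=\sM(wa)$, $w\in\mathfrak W$, with a map to the Fock module $\sF(a)$. There is a pairing $\langle\cdot,\cdot\rangle$ between $\sF(-a)$ and $\sF(a)$ such that $\langle1,1\rangle=1$ and $\sJ_n$ is adjoint to $-\sJ_{-n}$. Then $\sW^i_n$ is adjoint to $(-1)^{\Delta_i}\sW^i_{-n}$, and the pairing pulls back to the Kac--Shapovalov pairing of $\sM(-a)$ with $\sM(a)$.

By a \emph{vector} we mean a power series in $\Lambda$ with coefficients in $\C(a,t)[m][x]$. Its \emph{coordinates} are its coefficients in the PBW basis, and its poles and residues are those of its coordinates.

\begin{thm}[{\cite[Theorem 1.4.1]{BFN}}]\label{thm:BFN}
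There is a vector $\GG=1+\sum_{d\geq1}\Lambda^d\GG_d$, with $\GG_d$ of level $d$, such that $\sW^i_n\GG=\delta_{i,\ell}\delta_{n,1}\Lambda\GG$ for $n\geq1$. After multiplying $\sW^\ell$ by a non-zero constant, we have $\langle\GG(-a),\GG(a)\rangle=Z_0$ with $\q=\Lambda^2$.
\end{thm}

We keep this normalization of $\sW^\ell$. The signs left undetermined in \cite{BFN} do not affect the norm.

\subsection{Airy structures and topological recursion}

Give degree $1$ to $x^j_n$, $\hbar\,\partial/\partial x^j_n$ and $t$, and regard the other parameters as scalars. A family of differential operators is an \emph{Airy structure} if two conditions hold. First, an invertible linear recombination brings it to the form $\hbar\,\partial/\partial x^j_n+(\text{degree}\geq2)$. Second, its commutators lie in $\hbar$ times the left ideal it generates. Such a family annihilates a unique series $\exp(\sum\hbar^{g-1}F_{g,n})$, where $F_{g,n}$ has degree $n\geq1$ in $x$, $2g\in\mathbb Z_{\geq0}$ and $2g-2+n>0$. This series is called the partition function. The $F_{g,n}$ are computed by a recursion on $2g-2+n$, the topological recursion \cite{KS,BBCCN}.

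\section{Residues of the instanton partition function}\label{sec:geom}

In this section $\e_1$ and $\e_2$ are independent variables. Our aim is the following result.

\begin{thm}\label{thm:geom}
Assume that $\beta\geq0$. The terms of $\log\cZ$ with a negative power of $\tau$ are independent of $a$, and they vanish if $\beta\geq2$. The series $Z_R$ has the following properties.
\begin{enumerate}
\item The coefficient of $\q^d$ is a Weyl-invariant rational function, polynomial in the masses and homogeneous of degree $-\beta d$.
\item The series $\e_1\e_2\log Z_R$ has no pole along $\e_1=0$ or $\e_2=0$.
\item All other poles of $Z_R$ are simple and lie on the hyperplanes $\Pi_\nu$. We have
\begin{equation}\label{eq:Zrec}
\Res_\nu Z_R=\q^{|\nu|}\rho_\nu\,e_\nu\,Z_R(a_\nu),
\end{equation}
where $\rho_\nu$ is a non-zero rational function on $\Pi_\nu$ which does not depend on $R$.
\end{enumerate}
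\end{thm}

\subsection{Modifications along a line at infinity}

Let $E$ be a framed $G$-bundle, or a framed torsion-free sheaf of rank $N$. The framing extends uniquely to a trivialization $\sigma$ on the formal neighbourhood of $D_2$ which agrees with the framing along $D_1$. Indeed, the obstructions and the ambiguities lie in the cohomology of sums of copies of $\cO_{\PP^1}(-1)$. The same holds in families.

For a cocharacter $\lambda$ of $T_G$, let $E^\lambda$ agree with $E$ away from $D_2$ and have $y_2^\lambda\sigma$ as a frame along $D_2$. Then $E^\lambda$ is trivialized along $D_2$, and the weights of this trivialization are obtained by replacing $a$ with $a+\e_2\lambda$. Its restriction to $D_1$ is identified with a fixed bundle, the modification of the trivial one. A sheaf with these two structures again has a canonical formal frame along $D_2$, so the operation $E\mapsto E^\lambda$ is invertible. It gives a canonical isomorphism
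\begin{equation}\label{eq:hecke}
H^1(X,E_{R_j}(-D_1-D_2))\cong H^1(X,E^\lambda_{R_j}(-D_1-D_2)),
\end{equation}
because the two sheaves contain a common subsheaf whose quotients are iterated extensions of the acyclic sheaf $\cO_{D_2}(-1)$.

Let $\pr\colon X\to\PP^1$ be the projection to the coordinate $y_1$.

\subsection{Fixed points}

\begin{lem}\label{lem:fixed}
Let $T'\subset T$ be a connected subtorus whose Lie algebra is a hyperplane $\{L=0\}$, with $L$ not proportional to $\e_1$ or $\e_2$. Then $o$ is the only $T'$-fixed point of $\cU^d$, unless $L$ is proportional to some $L_\nu$ with $\nu=(\alpha,r,s)$ and $rs\leq d$. In that case the other fixed points form one $T$-orbit
\[
C_\nu=\{(E_c,(d-rs)\cdot0):c\in\C^*\},\qquad E_c\in\Bun^{rs}.
\]
For $\lambda=-s\alpha$, the bundle $E_c^\lambda$ is trivial on the line $y_1=0$. The fibre of $V$ at $E_c$ has $T'$-character $\chi_R(a)-\chi_R(a_\nu)$.
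\end{lem}

\begin{proof}
The group $T'$ fixes only the origin of $\A^2$, so we only have to find the fixed bundles. If $L$ does not involve $a$, then $T_G\subset T'$. A fixed bundle then reduces to $T_G$, and is trivial.

Suppose that $L$ involves $a$. A framed bundle $E$ is trivial on the fibres of $\pr$ over an open set containing $\infty$. Over this open set, the framing along $D_2$ extends uniquely to a trivialization. Comparing it with $\sigma$ gives an element
\[
\exp\Big(\sum_{r,s\geq1}\xi_{r,s}\,y_1^{-r}y_2^{-s}\Big),\qquad\xi_{r,s}\in\operatorname{Lie}G,
\]
where rational functions of $y_1$ are expanded at infinity. The $\xi_{r,s}$ determine $E$. Indeed, two bundles with the same coefficients are isomorphic over an open union of fibres, and the isomorphism is regular along $D_2$. Its polar divisor is a union of fibres disjoint from $D_2$, hence is empty.

The $\alpha$-component of $\xi_{r,s}y_1^{-r}y_2^{-s}$ has weight $L_{(\alpha,r,s)}$, and the weight of the Cartan component does not involve $a$. For a fixed bundle, every non-zero component has weight proportional to $L$. So a non-trivial fixed bundle has a single component $cX_\alpha y_1^{-r}y_2^{-s}$, with $X_\alpha$ a root vector, and $L$ is proportional to $L_{(\alpha,r,s)}$.

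These bundles exist. They are induced from the root subgroup $\mathrm{SL}_2$, and by the action of $T$ it suffices to construct one of them. Glue the trivial bundle on $\{y_2\neq0\}$ with frame $\sigma=(v_1,v_2)$ to the trivial bundle on $\{y_1\neq0\}$ with frame $(v_1,v_2+y_1^{-r}y_2^{-s}v_1)$. The result extends over the origin, with local frame
\[
y_2^{-s}v_1+y_1^rv_2,\qquad y_2^sv_2 .
\]
The section $v_1$ vanishes on the subscheme $y_1^r=y_2^s=0$, so the instanton number is $rs$. On the line $y_1=0$ the displayed frame equals $y_2^\lambda\sigma$. Hence $E_c^\lambda$ is trivial on this line, and the fibre of $E_c$ at the origin has the weights of $a_\nu=a+\e_2\lambda$.

Finally, compare the Lefschetz formulas on $X$ for $(E_c)_{R_j}(-D_1-D_2)$ and for the trivial bundle with the same twist. The latter is acyclic, and the two formulas differ only at the origin. This gives the character of $V$.
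\end{proof}

\subsection{Gluing}

Let $\cU^d_\lambda\subset\cU^d$ be the open set where $E^\lambda$ is trivial on the generic fibre of $\pr$. We will define a morphism $\delta_\lambda\colon\cU^d_\lambda\to\Sym^{I_0d}\PP^1$. Its value at $(E,C)$ is supported on $\pr(C)$ and on the points over which $E^\lambda$ is non-trivial. For $\lambda=0$ we have $\cU^d_0=\cU^d$, and $\delta_0$ takes values in $\Sym^{I_0d}\A^1$.

\begin{lem}\label{lem:glue}
Let $d=d'+d''$, and let $Y\subset\cU^{d'}\times\cU^{d''}_\lambda$ be the open set where $\delta_0$ and $\delta_\lambda$ have disjoint supports. There is a morphism $g\colon Y\to\cU^d_\lambda$ with the following properties.
\begin{enumerate}
\item It is the base change, along $\delta_\lambda$, of the addition map on disjoint pairs in $\Sym^{I_0d'}\A^1\times\Sym^{I_0d''}\PP^1$. In particular it is \'etale. The analogous base change for degrees not divisible by $I_0$ is empty.
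\item It is $T$-equivariant, if $a$ is replaced by $a+\e_2\lambda$ in the action on $\cU^{d'}$.
\item We have $g(o,E)=(E,d'\cdot0)$ and $g^*\cF^d\cong\cF^{d'}\boxtimes\cF^{d''}$.
\end{enumerate}
For $\lambda=0$ these identifications are associative and commutative.
\end{lem}

\begin{proof}
We first work with the Gieseker spaces of framed torsion-free sheaves of rank $N$. Suppose that $E^\lambda$ is trivial on the generic fibre. Let $\delta_\lambda(E)$ be the determinant divisor of the generically acyclic complex $R\pr_*E^\lambda(-D_2)$. It has degree $c_2(E)$ and is defined in families. Over its complement, $E^\lambda$ is canonically trivialized by its frame along $D_2$.

Suppose that $\delta_\lambda(E)=\delta'+\delta''$, with disjoint supports and $\infty\notin\delta'$. Glue $E^\lambda$ over $\PP^1\setminus\delta''$ to the trivial bundle over $\PP^1\setminus\delta'$. This gives a framed sheaf $E'$ with $\delta_0(E')=\delta'$. Exchanging the roles of $\delta'$ and $\delta''$ gives a sheaf which agrees with $E^\lambda$ near $D_1$ and is trivialized along $D_2$. It is therefore $(E'')^\lambda$ for a unique framed sheaf $E''$. Conversely, $E'$ and $(E'')^\lambda$ glue along their canonical trivializations to give $E^\lambda$. These operations are mutually inverse and work in families. They prove the analogues of (1) and (2) for Gieseker spaces.

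The map $\pi$ from a Gieseker space to the ADHM variety records the double dual and the cycle of singularities. It is proper and satisfies $\pi_*\cO=\cO$. The divisor $\delta_\lambda$ is constant on its fibres, and gluing is compatible with double duals and with cycles. Thus $\delta_\lambda$, the gluing isomorphism and its inverse all descend to the ADHM varieties.

A $G$-bundle on $\PP^1$ is trivial if and only if its associated vector bundle of rank $N$ is trivial. So the same construction applies to $G$-bundles, and $E$ comes from a framed $G$-bundle if and only if $E'$ and $E''$ do. Since closures commute with \'etale base change, we obtain (1), (2) and the formula for $g(o,E)$.

For a $G$-bundle $E$, the complex $R\pr_*E^\lambda_{R_j}(-D_2)$ is supported on $\delta'\sqcup\delta''$. It is the direct sum of the corresponding complexes for $E'$ and $(E'')^\lambda$. By \eqref{eq:hecke}, $g^*V$ is the direct sum of the bundles $V$ on the two factors. Direct image from the open set of bundles commutes with \'etale base change and with external products, which gives (3). The last assertion is clear from the construction.
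\end{proof}

\subsection{Proof of Theorem~\ref{thm:geom}}

\emph{Step 1: the poles.} The denominator of $\ch\Gamma(\cF^d)$ is a product of factors $1-\chi$, for characters $\chi$ of $T$. Only the components of these divisors through the identity matter for the expansion in $\tau$. They are connected subtori $T'$ of codimension one.

Let $\mathfrak p$ be the prime ideal of $T'$ in the representation ring of $T$, with the mass characters adjoined. Write $K(\cdot)$ for the Grothendieck group of equivariant coherent sheaves, localized at $\mathfrak p$. By Thomason's theorem \cite{Tho}, direct image from the $T'$-fixed locus is an isomorphism on $K$. So there is no pole along $T'$ if $o$ is the only fixed point. By Lemma~\ref{lem:fixed}, the possible poles are $\e_1=0$, $\e_2=0$ and the $\Pi_\nu$ with $|\nu|\leq d$.

\emph{Step 2: the residues.} Let $T'$ correspond to $\nu=(\alpha,r,s)$. The group $K(\cU^d\setminus o)\cong K(C_\nu)$ is the residue field of $\mathfrak p$, with generator $[\cO_{C_\nu}]$. Let $\eta_d[\cO_{C_\nu}]$ be the class of $\cF^d$ in it. The normalization of $C_\nu\cup\{o\}$ is an affine line. Its ring of functions has character $1/(1-\chi)$, where $\chi$ is trivial on $T'$ and independent of $d$. Therefore $(1-\chi)\ch\Gamma(\cF^d)$ is regular along $T'$, with value $\eta_d$.

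Apply Lemma~\ref{lem:glue} with $\lambda=-s\alpha$, $d''=rs$ and $d'=d-rs$. The divisor $\delta_\lambda(E_c)$ is $T'$-invariant and does not contain $0$, so it is supported at $\infty$. Hence $\{o\}\times C_\nu\subset Y$. This is the whole fixed locus of $Y$. Indeed, $o\notin\cU^{rs}_\lambda$, and the shifted action on $\cU^{d'}$ fixes only $o$ because $a_\nu$ is not resonant. So $g^{-1}(C_\nu)=\{o\}\times C_\nu$, and $g$ maps it isomorphically onto $C_\nu$. In $K(\cU^{d'})$ the class of $\cF^{d'}$ is its character times $[\cO_o]$. Pulling back by $g$ now gives
\[
\eta_d=\eta_{rs}\cdot\ch\Gamma(\cF^{d-rs})(a_\nu).
\]

For $d=rs$, the curve $C_\nu$ is the $T'$-fixed locus of the smooth variety $\Bun^{rs}$. Hence $\eta_{rs}$ is the supercharacter of $\bigwedge^\bullet V$ at $E_c$, divided by that of the exterior algebra of the conormal space. The conormal space has $2hrs-1$ weights, all non-zero and independent of $R$. We conclude that
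\begin{equation}\label{eq:Krec}
\Res_\nu\cZ=\q^{rs}\big(\rho_\nu e_\nu+O(\tau)\big)\cZ(a_\nu),
\end{equation}
where $\rho_\nu^{-1}$ is a non-zero constant times the product of the conormal weights.

\emph{Step 3: the logarithm.} Consider the sheaves $\delta_{0*}\cF^d$ on $\Sym^{I_0d}\A^1$, and the zero sheaf on the other symmetric powers. Grade them by the scaling of $y_2$. The functions on the ADHM variety have non-negative degree, and those of degree zero come from $\Sym^{I_0d}\A^1$. So the graded pieces are coherent and the grading is bounded below. By Lemma~\ref{lem:glue} with $\lambda=0$, these sheaves factorize.

Okounkov's factorization lemma \cite[Lemma 5.3.4]{Oko} says that the generating series of the Euler characteristics of factorizable sheaves on $\Sym^nS$ is the plethystic exponential of the Euler characteristic of a series of $K$-classes on $S$. For $S=\A^1$, the latter is $f/(1-q_1)$, where the coefficients of $f$ in $\q$ and $q_2$ are Laurent polynomials in the other variables. Hence every coefficient of $\log\cZ$ in $\q$ and $q_2$ has at most a simple pole at $q_1=1$. The same then holds for the rational functions $[\q^d]\log\cZ$. By symmetry it holds at $q_2=1$ too. This proves (2), for every coefficient in $\tau$.

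\emph{Step 4: the limit.} The coefficient of $\q^d\tau^j$ in $\log\cZ$ is Weyl invariant and homogeneous of degree $j-\beta d$. Suppose that the terms with $j<0$ are independent of $a$ in all orders below $\q^d$, and divide $\cZ$ by their exponential. This preserves \eqref{eq:Krec}, and makes the coefficients below $\q^d$ regular at $\tau=0$. By \eqref{eq:Krec}, the terms with $j<0$ in the coefficient of $\q^d$ have no pole on any $\Pi_\nu$. They coincide with the corresponding terms of $\log\cZ$.

By Steps 1 and 3, these terms multiplied by $\e_1\e_2$ are Weyl-invariant polynomials, of degree $2+j-\beta d\leq1$. So they are independent of $a$, and zero if $\beta\geq2$. By induction, $Z_R$ is the value at $\tau=0$ of $\cZ$ divided by a factor independent of $a$. Now \eqref{eq:Zrec} follows from \eqref{eq:Krec}, and (1) is clear. \qed

\section{Whittaker-like vectors}\label{sec:ward}

From now on we use the specialization of Section~\ref{sec:W}. The ratio $\e_1/\e_2$ is irrational, so the hyperplanes $\Pi_\nu$ remain distinct.

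\subsection{Singular vectors}

The determinant formula in the next lemma is known, see \cite{KW}. We include the short proof because it also identifies the radical.

\begin{lem}\label{lem:kac}
The Gram determinant of the pairing between $\sM(-a)$ and $\sM(a)$ at level $d$ is $\prod_\nu L_\nu^{p(d-|\nu|)}$, up to a non-zero constant and a power of $t$. At a generic point of $\Pi_\nu$, the radical of $\sM(a)$ is generated by a singular vector of level $|\nu|$ and is isomorphic to the simple module $\sM(a_\nu)$. The inverse Gram matrix has at most a simple pole along $\Pi_\nu$.
\end{lem}

\begin{proof}
Let $A_d(a)$ be the determinant of $\sM(a)\to\sF(a)$ at level $d$. It is non-zero, and the Gram determinant is $A_d(a)A_d(-a)$ up to a constant and a power of $t$. The mode $\sW^i_{-r}$ has degree at most $\Delta_i-1$ in $a$, and it occurs $\sum_{s\geq1}p(d-rs)$ times in the PBW monomials of level $d$. Since $\sum_i(\Delta_i-1)=|\Phi|/2$, the Gram determinant has degree at most $\sum_\nu p(d-|\nu|)$ in $a$.

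Let $\nu=(\alpha,r,s)$ with $\alpha$ simple, and let $a\in\Pi_\nu$. We use the description of Virasoro Fock modules at irrational level by Feigin and Fuchs \cite{FF}. For the field in (W2), the Fock module of momentum $r\e_1+s\e_2$ is a Verma module. Its unique proper non-zero submodule starts at level $rs$ and is isomorphic to the Fock module of momentum $r\e_1-s\e_2$. The Fock module of momentum $-r\e_1-s\e_2$ is its contragredient.

By (W2), the image of $\sM(-a)$ in $\sF(-a)$ therefore has codimension at least $p(d-rs)$ at level $d$. So $L_\nu^{p(d-rs)}$ divides $A_d(-a)$. The Gram determinant is Weyl invariant, hence divisible by the stated product, and the degree bound forces equality.

It follows that $A_d(a)$ does not vanish identically on $\Pi_\nu$. Thus $\sM(a)\cong\sF(a)$ at a generic point of $\Pi_\nu$, and this module contains $\sF(a_\nu)\cong\sM(a_\nu)$ at level $rs$. This submodule is simple, since $a_\nu$ is not resonant. Its dimension at level $d$ is the order of vanishing of the determinant. So it is the whole radical, and the pole of the inverse matrix is simple. Weyl invariance gives the same conclusion for every root.
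\end{proof}

\subsection{Ward systems and Airy structures}

\begin{defin}
A \emph{Ward system of order $k\in\mathbb Z$} is a family
\[
\sH^i_n=\sW^i_n-\sum_{d\geq n}\Lambda^d\,\sY^i_{n,d},\qquad1\leq i\leq\ell,\quad n\geq1,
\]
where $\sY^i_{n,d}$ is an ordered polynomial in non-positive modes with coefficients in $\C[m,t]$, of level $d-n$ and weight $\Delta_i-dk$. A \emph{solution} is a vector $\psi=1+\sum_{d\geq1}\Lambda^d\psi_d$, with $\psi_d$ of level $d$, annihilated by all $\sH^i_n$.

A vector is \emph{semiclassical of order $k$} if it equals $\exp(\hbar^{-1}\sum_{d\geq1}\Lambda^dF_d)$, where $F_d\in\cO[x]$ has level $d$ and weight $2-dk$.
\end{defin}

Positive Heisenberg modes act by $\hbar$ times a derivative. So if $\psi=e^{F/\hbar}$ and $F$ has coefficients in $\cO[x]$, then
\begin{equation}\label{eq:regular}
\psi^{-1}(\sY\psi)\text{ has coefficients in }\cO[x]\text{ for every }\sY\in\cA[m].
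\end{equation}

\begin{lem}\label{lem:tri}
Let $v\in\C(a,t)[m][x]$ have level $d\geq1$. If $\sW^i_nv\in\cO[x]$ for all $i$ and all $n\geq1$, then $\hbar v\in\cO[x]$. If all these $\sW^i_nv$ vanish, then $v=0$.
\end{lem}

\begin{proof}
For $n\geq1$ the operator $\hbar^{-1}\sW^i_n$ preserves $\cO[x]$. Modulo $t$ it is the vector field
\[
\sum_j\partial_jP_i(a)\,n\frac{\partial}{\partial x^j_n}+\Big(\text{terms in }\frac{\partial}{\partial x^j_{n'}}\text{ with }n'>n\Big).
\]
The matrix $(\partial_jP_i)$ is invertible over $\C(a)$, so no non-zero polynomial of positive level is annihilated by all these vector fields. Suppose that $v\neq0$, and let $c$ be minimal with $t^cv\in\cO[x]$. The reduction of $t^cv$ is non-zero, so $\hbar^{-1}\sW^i_n(t^cv)=t^{c-2}\sW^i_nv$ is non-zero modulo $t$ for some $i$ and $n$. Both assertions follow.
\end{proof}

\begin{prop}\label{prop:ward}
Let $\psi$ be a solution of a Ward system of order $k$.
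\begin{enumerate}
\item It is the only solution. It has Weyl-invariant coordinates and is semiclassical of order $k$.
\item Its pairing with any PBW monomial of $\sM(-a)$ is polynomial in $(a,m,t)$.
\item Put $\Lambda=\hbar\mathsf T$, with $\mathsf T$ a scalar. For regular $a$, the $\sH^i_n$ form an Airy structure whose partition function is $\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The lowest term of the difference of two solutions is annihilated by all positive modes, so it vanishes by Lemma~\ref{lem:tri}. Uniqueness gives homogeneity and Weyl invariance. Suppose that $\psi=\psi^{<}+\Lambda^dv+O(\Lambda^{d+1})$, where $\psi^<=\exp(\hbar^{-1}\sum_{j<d}\Lambda^jF_j)$ and $F_j\in\cO[x]$. By \eqref{eq:regular}, the coefficient of $\Lambda^d$ in the equation $(\psi^<)^{-1}\sH^i_n\psi=0$ shows that $\sW^i_nv\in\cO[x]$. Hence $F_d=\hbar v$ lies in $\cO[x]$.

(2) Take an element of $\cA[m][[\Lambda]]$. In each ordered monomial ending with a positive mode $\sW^i_n$, replace this mode by $\sum_d\Lambda^d\sY^i_{n,d}$, reorder using (W3), and repeat. Each replacement raises the order in $\Lambda$. So every element is congruent, modulo the closed left ideal generated by the $\sH^i_n$, to a series in $\Lambda$ of polynomials in non-positive modes. We call this series a remainder. The pairing of $\psi$ with a PBW monomial is $\langle1,\sY\psi\rangle$ for some $\sY\in\cA$. Replacing $\sY$ by its remainder and using (W4), we see that it is polynomial.

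(3) The part of degree one of $\sH^i_n$ is $\sum_j\partial_jP_i(a)\sJ^j_n$, and there is no part of degree zero. This gives the first condition. By (W3), $\hbar^{-1}[\sH^i_n,\sH^{i'}_{n'}]$ lies in $\cA[m][[\Lambda]]$. It annihilates $\psi$, and so does its remainder. The lowest coefficient $\sY$ of the remainder then satisfies $\sY\cdot1=0$, so the remainder is zero. This is the second condition. Finally, (1) shows that $\psi$ has the form required of a partition function.
\end{proof}

\subsection{Residues and pairings}

Let $\psi$ solve a Ward system. By Proposition~\ref{prop:ward}(2) and Lemma~\ref{lem:kac}, its poles outside $t=0$ are simple and lie on the $\Pi_\nu$. Moreover $\Res_\nu\psi$ lies in the radical of $\sM(a)$. The operators $\sH^i_n$ do not depend on $a$, so they annihilate $\Res_\nu\psi$. The radical is the simple module $\sM(a_\nu)$, in which the equations have only one solution up to a scalar. Hence $\Res_\nu\psi$ is the image of $\Lambda^{|\nu|}\psi(a_\nu)$ under a homomorphism $\sM(a_\nu)\to\sM(a)$.

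This applies to $\GG$, which solves a Ward system of order $h$. We denote the corresponding homomorphism by $\iota_\nu$, so that $\iota_\nu(1)=\Res_\nu\GG_{|\nu|}$.

\begin{defin}
A vector $v$ is \emph{recursive with factors $c_\nu$} if its coordinates are Weyl invariant, its poles outside $t=0$ are simple and lie on the $\Pi_\nu$, and
\begin{equation}\label{eq:vrec}
\Res_\nu v=\Lambda^{|\nu|}\,c_\nu\,\iota_\nu\big(v(a_\nu)\big)\qquad\text{for all }\nu .
\end{equation}
\end{defin}

Since $\iota_\nu$ commutes with the modes, the vectors which are recursive with given factors form a module over $\cA[m][[\Lambda]]$. This observation underlies the construction in the next section.

\begin{lem}\label{lem:pair}
Let $v$ and $v'$ be recursive with factors $c_\nu$ and $c'_\nu$, with coefficients of $\Lambda^d$ of level $d$. Put $S(a)=\langle v'(-a),v(a)\rangle$. Then the poles of $S$ outside $t=0$ are simple and lie on the $\Pi_\nu$. For $\nu=(\alpha,r,s)$ and $\bar\nu=(-\alpha,r,s)$,
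\[
\Res_\nu S=\Lambda^{2rs}\rho_\nu\,c_\nu(a)\,c'_{\bar\nu}(-a)\,S(a_\nu).
\]
Moreover $\iota_\nu\neq0$, and every solution of a Ward system is recursive for suitable factors.
\end{lem}

\begin{proof}
Let $u'$ and $u$ lie in the radicals of $\sM(-a)$ and $\sM(a)$ on $\Pi_\nu$. Choose extensions $\tilde u'$ and $\tilde u$ which are regular near its generic point. The value $B(u',u)$ of $L_\nu^{-1}\langle\tilde u',\tilde u\rangle$ on $\Pi_\nu$ does not depend on the extensions, and $B$ is an invariant pairing. Its pull-back by $\iota_{\bar\nu}$ and $\iota_\nu$ is therefore a multiple $b_\nu$ of the pairing between $\sM(-a_\nu)$ and $\sM(a_\nu)$.

The vectors $L_\nu v'(-a)$ and $L_\nu v(a)$ are extensions of the two residues. So $L_\nu S$ is regular, and we obtain the stated formula with $b_\nu$ in place of $\rho_\nu$. Now take $v=v'=\GG$. Theorem~\ref{thm:BFN} and Theorem~\ref{thm:geom} for $R=0$ give $b_\nu=\rho_\nu\neq0$. Thus $\iota_\nu\neq0$, and every homomorphism $\sM(a_\nu)\to\sM(a)$ is a multiple of $\iota_\nu$.
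\end{proof}

\section{Gaiotto vectors with matter}\label{sec:matter}

\subsection{Construction}

\begin{thm}\label{thm:exist}
Let $R$ be any representation and put $k=h-I(R)$. There is a vector $\GG_R$ which is semiclassical of order $k$ and recursive with factors $e^R_\nu$. Any such vector solves a Ward system of order $k$. It is unique if $k\geq1$. If $k=0$, it is unique up to the formal changes of coordinate generated by the operators $\exp(c\Lambda^d\sW^1_{-d}/\hbar)$, with $c\in\C$ and $d\geq1$.
\end{thm}

We call any such $\GG_R$ a \emph{Gaiotto vector with matter $R$}.

\begin{proof}
\emph{Step 1: the one-loop determinant.} Let $\chi_j(a)$ be the $j$-th summand of \eqref{eq:chi} at $m_j=0$, and set
\[
\gamma(a)=-\sum_j\sum_{n\geq1}\frac{(n-1)!}{m_j^n}\,[\tau^n]\chi_j(a),\qquad\mu=\prod_jm_j^{I(R_j)}.
\]
The series $\hbar\gamma$ has weight $2$, and its coefficients lie in $\C[\h]^{\mathfrak W}[t]$. If $\chi_j(a)-\chi_j(a_\nu)=\sum_ue^{-\tau u}$, then $\sum_uu^n=(-1)^nn!\,[\tau^n](\chi_j(a)-\chi_j(a_\nu))$. Expanding $\log(1+u/m_j)$ gives
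\begin{equation}\label{eq:cobound}
e_\nu=\mu^{|\nu|}\exp\big(\gamma(a)-\gamma(a_\nu)\big)\qquad\text{on }\Pi_\nu .
\end{equation}

\emph{Step 2: a solution at large mass.} In Steps 2 and 3 we allow coefficients in $\C[[m^{-1}]][m]$, and all conditions are imposed on the coefficient of each monomial in the masses. By (W4), there is a series $\widehat\gamma$ in the $m_j^{-1}$, of weight $2$, whose coefficients are ordered polynomials in zero modes and such that $\widehat\gamma\cdot1=\hbar\gamma(a)$. Define
\begin{equation}\label{eq:dress}
v=e^{\gamma(a)}\,\exp(-\widehat\gamma/\hbar)\;\GG\big|_{\Lambda\to\mu\Lambda}.
\end{equation}
Its constant term in $\Lambda$ is $1$.

The vector $\GG$ is recursive with factors $1$. The substitution multiplies the factors by $\mu^{|\nu|}$, and the operator $\exp(-\widehat\gamma/\hbar)$ preserves them. The scalar $e^{\gamma(a)}$ multiplies them by $e^{\gamma(a)-\gamma(a_\nu)}$. By \eqref{eq:cobound}, $v$ is recursive with factors $e_\nu$.

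Next, let $\sY$ have weight $2$ and be small in the $m^{-1}$-adic or $\Lambda$-adic sense. Write $\exp(\theta\sY/\hbar)e^{F/\hbar}=e^{F(\theta)/\hbar}$. Then
\[
\partial_\theta F(\theta)=e^{-F(\theta)/\hbar}\big(\sY e^{F(\theta)/\hbar}\big).
\]
By \eqref{eq:regular}, this flow preserves regularity of $F$ at $t=0$. It also preserves its weight, where $\Lambda$ is given weight $k$. Since $\GG$ is semiclassical of order $h$, the vector $v$ is semiclassical of order $k$.

\emph{Step 3: removing negative powers of the masses.} Write $v=\exp(\hbar^{-1}\sum\Lambda^dF_d)$, and suppose that $F_1,\dots,F_{d-1}$ are polynomial in the masses. Let $F_d^-$ be the sum of the terms of $F_d$ in which some mass has a negative exponent. Then $\hbar^{-1}F_d^-$ is the corresponding part of the coefficient $v_d$.

The $e_\nu$ are polynomial in the masses. By \eqref{eq:vrec}, so are all residues of $v_d$. Hence $F_d^-$ has no pole outside $t=0$. Its coordinates are Weyl invariant, and its coefficients lie in $\cO[x]$. By \eqref{eq:sat}, $F_d^-=\sY\cdot1$, where $\sY$ is a series in the masses of polynomials in non-positive modes, of level $d$ and weight $2-dk$.

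Replace $v$ by $\exp(-\Lambda^d\sY/\hbar)v$. The new vector is still recursive with factors $e_\nu$, and it is still semiclassical by Step 2. The terms $F_1,\dots,F_{d-1}$ are unchanged, and $F_d$ has become polynomial in the masses. The process converges $\Lambda$-adically to a vector $\GG_R$.

\emph{Step 4: Ward identities.} Let $\GG_R$ be any vector with the two stated properties, and fix $i$ and $n\geq1$. Suppose that we have found $\sY^i_{n,d'}$ for $d'<d$ such that
\[
v'=\Big(\sW^i_n-\sum_{d'<d}\Lambda^{d'}\sY^i_{n,d'}\Big)\GG_R=\Lambda^dv'_d+O(\Lambda^{d+1}).
\]
This holds for $d=n$ by the level grading. The vector $v'$ is recursive, so \eqref{eq:vrec} shows that its lowest coefficient $v'_d$ has no pole outside $t=0$. By \eqref{eq:regular}, $v'_d\in\cO[x]$. By \eqref{eq:sat}, $v'_d=\sY^i_{n,d}\cdot1$ for a polynomial $\sY^i_{n,d}$ of level $d-n$ and weight $\Delta_i-dk$. Induction on $d$ gives the Ward system.

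\emph{Step 5: uniqueness.} Suppose that two Gaiotto vectors agree below level $d$. Their coefficients at level $d$ have the same residues. By \eqref{eq:sat} they differ by $\hbar^{-1}u$, where $u\in\sM[m]$ has level $d$ and weight $2-dk$. A non-zero element of $\sM[m]$ of positive level has weight at least $2$, with equality only for multiples of $\sW^1_{-d}\cdot1$. So $u=0$ if $k\geq1$. If $k=0$, we remove $u$ by an operator $\exp(c\Lambda^d\sW^1_{-d}/\hbar)$. This preserves both properties, and we continue by induction.
\end{proof}

\subsection{Characterization by Ward identities}

We now show that the recursion \eqref{eq:vrec} is forced by the existence of Ward identities. For a solution $\psi=1+\Lambda\psi_1+\cdots$ of a Ward system, the \emph{one-instanton condition} is
\begin{equation}\label{eq:one}
\Res_\nu\psi_1=e_\nu\,\Res_\nu\GG_1\qquad\text{for }\nu=(\alpha,1,1),\ \alpha\in\Phi .
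\end{equation}

\begin{thm}\label{thm:rigid}
Let $k=h-I(R)\geq0$, and let $\psi$ solve a Ward system of order $k$, with factors $c_\nu$. If $k\geq2$, assume \eqref{eq:one}. If $k\leq1$, assume that $c_\nu=e_\nu$ for $|\nu|\leq2$. Then $\psi$ is a Gaiotto vector with matter $R$.
\end{thm}

The proof rests on the fact that two resonances of the same level rarely interact.

\begin{lem}\label{lem:double}
Let $\delta$ be an element of level $d$ whose poles outside $t=0$ are simple and lie on the $\Pi_\nu$ with $|\nu|=d$. Assume that each residue is a singular vector or zero. Fix $\nu=(\alpha,r,s)$ with $rs=d$. Then the poles of $\Res_\nu\delta$ outside $t=0$ are simple. They lie on the $2h-4$ hyperplanes $\Pi_\nu\cap\Pi_{(\alpha',r,s)}$ with $(\alpha,\alpha')=1$.
\end{lem}

\begin{proof}
A pole lies on $\Sigma=\Pi_\nu\cap\Pi_{\nu'}$ for some $\nu'=(\alpha',r',s')$ with $r's'=d$ and $\alpha'\neq\pm\alpha$. On $\Sigma$ we can write
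\[
a=a^\perp+\e_1\xi_1+\e_2\xi_2,
\]
where $a^\perp$ is an arbitrary vector orthogonal to $\alpha$ and $\alpha'$, and $\xi_1,\xi_2$ are fixed rational combinations of $\alpha$ and $\alpha'$. Since $\e_1/\e_2$ is irrational, a resonance hyperplane containing $\Sigma$ has the form $\Pi_{(\zeta,(\zeta,\xi_1),(\zeta,\xi_2))}$. Here $\zeta$ belongs to the root system $\Phi'$ in the plane of $\alpha$ and $\alpha'$, which has type $A_1\times A_1$ or $A_2$.

No third hyperplane of level $d$ contains $\Sigma$. Otherwise there would be roots $\zeta,\zeta',\zeta+\zeta'$ on which $(\cdot,\xi_1)(\cdot,\xi_2)$ takes the value $d$. The real numbers $(\zeta,\xi_1)(\zeta',\xi_2)$ and $(\zeta',\xi_1)(\zeta,\xi_2)$ would then have sum $-d$ and product $d^2$, which is impossible.

Thus $v=L_\nu L_{\nu'}\delta$ is regular at the generic point of $\Sigma$. The pole of $\Res_\nu\delta$ along $\Sigma$ is at most simple, and it is present only if $v|_\Sigma\neq0$. Assume that it is present. By Lemma~\ref{lem:kac}, the zero modes act on $v|_{\Pi_\nu}$ by the highest weight $a_\nu$, and on $v|_{\Pi_{\nu'}}$ by the highest weight $a_{\nu'}$. So there is $w\in\mathfrak W$ such that $wa_\nu=a_{\nu'}$ on all of $\Sigma$.

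This $w$ fixes every $a^\perp$, hence lies in the Weyl group of $\Phi'$. By irrationality,
\[
w\xi_1=\xi_1,\qquad w(\xi_2-s\alpha)=\xi_2-s'\alpha' .
\]
The second equation shows that $w\neq1$. The first then shows that $\xi_1$ is orthogonal to a root of $\Phi'$. As $(\alpha,\xi_1)=r>0$ and $(\alpha',\xi_1)=r'>0$, this root is $\pm(\alpha-\alpha')$. Therefore $(\alpha,\alpha')=1$ and $r=r'$, and so $s=s'$. In a simply-laced root system there are $2h-4$ roots $\alpha'$ with $(\alpha,\alpha')=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
By Proposition~\ref{prop:ward} it is enough to prove that $c_\nu=e_\nu$ for all $\nu$. We show by induction on $d$ that some Gaiotto vector $\GG_R$ agrees with $\psi$ up to level $d$. Suppose that they agree below level $d$. Then $c_\nu=e_\nu$ for $|\nu|<d$. Let $\delta$ be the difference of the coefficients of $\psi$ and $\GG_R$ at level $d$.

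Both vectors are semiclassical, so $\hbar\delta\in\cO[x]$. By \eqref{eq:vrec}, the poles of $\delta$ outside $t=0$ lie on the $\Pi_\nu$ with $|\nu|=d$, and
\[
\Res_\nu\delta=(c_\nu-e_\nu)\,\iota_\nu(1).
\]
If these residues vanish, Step 5 of the proof of Theorem~\ref{thm:exist} completes the induction step. They vanish by assumption if $d=1$, and also if $d=2$ and $k\leq1$.

In the other cases, consider the function
\[
f=\langle\GG_d(-a),\delta(a)\rangle,
\]
which is homogeneous of degree $-d(h+k)$. By Proposition~\ref{prop:ward}(2), pairing with $\GG_d(-a)$ creates no new poles. By \eqref{eq:regular}, its value on any monomial in $x$ lies in $\cO$, so $\hbar f\in\cO$. Hence $\hbar f\prod_{|\nu'|=d}L_{\nu'}$ is a polynomial.

Fix $\nu=(\alpha,r,s)$ of level $d$, and let $\sigma_0(d)$ be the number of divisors of $d$. There are $2\sigma_0(d)-1$ other resonances of level $d$ with root $\pm\alpha$. Their linear forms restrict on $\Pi_\nu$ to non-zero multiples of $t$, and the remaining linear forms are prime to $t$. By Lemma~\ref{lem:double},
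\[
t^{2\sigma_0(d)+1}\prod_{(\alpha,\alpha')=1}L_{(\alpha',r,s)}\cdot\Res_\nu f
\]
is a polynomial on $\Pi_\nu$. It is homogeneous of degree
\[
2h-2+2\sigma_0(d)-d(h+k).
\]
If $k\geq2$ and $d\geq2$, this is at most $2h-2-dh<0$, because $\sigma_0(d)\leq d$. If $k\geq0$ and $d\geq3$, it is at most $(2-d)(h-2)<0$, because $\sigma_0(d)\leq d-1$ and $h\geq3$. So $\Res_\nu f=0$. On the other hand, the proof of Lemma~\ref{lem:pair} gives $\Res_\nu f=\rho_\nu(c_\nu-e_\nu)$. Since $\rho_\nu\neq0$, we get $c_\nu=e_\nu$.
\end{proof}

\subsection{The instanton partition function}

\begin{thm}\label{thm:AGT}
Let $R$ and $R'$ be representations with $\beta=2h-I(R)-I(R')\geq0$. Choose Gaiotto vectors for $R$ and for $R'^*$, the latter with the masses of $R'$. Put
\[
B(\q)=\big\langle\GG_{R'^*}(-a),\GG_R(a)\big\rangle,\qquad\q=\Lambda^2 .
\]
\begin{enumerate}
\item If $\beta\geq3$, then $Z_{R\oplus R'}=B$.
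\item If $\beta\in\{1,2\}$, then $Z_{R\oplus R'}=C\cdot B$, for a series $C(\q)$ independent of $a$.
\item If $\beta=0$, there are $u\in\q\,\C[[\q]]$ and a series $C(\q)$ independent of $a$ such that
\[
Z_{R\oplus R'}(\q)=C(\q)\,\exp\Big(\frac{(a,a)}{2\hbar}\,u(\q)\Big)\,B\big(\q e^{u(\q)}\big).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Write $Z=Z_{R\oplus R'}$. We first check that $B$ has the properties listed in Theorem~\ref{thm:geom}. The coefficient of $\q^d$ in $B$ is Weyl invariant, polynomial in the masses and homogeneous of degree $-\beta d$. By Wick's theorem, the logarithm of the pairing of $e^{F'/\hbar}$ with $e^{F/\hbar}$ is a sum over connected bipartite graphs, as in \cite[Section 4]{BBCC}. Each vertex contributes $\hbar^{-1}$ and each edge contributes $\hbar$. So $\hbar\log B$ has coefficients in $\cO$, as does $\hbar\log Z$. Since $\chi_{R'^*}(-a)=\chi_{R'}(a)$, we have $e^{R'^*}_{\bar\nu}(-a)=e^{R'}_\nu(a)$. By Lemma~\ref{lem:pair}, $B$ satisfies the recursion \eqref{eq:Zrec} for $R\oplus R'$.

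Suppose that $Z$ and $B$ agree below order $d$. By \eqref{eq:Zrec}, the difference $f$ of their coefficients of $\q^d$ has no pole on any $\Pi_\nu$. It is also the difference of the coefficients of their logarithms, so $\hbar f\in\cO$. Thus $\hbar f$ is a Weyl-invariant polynomial in $(a,m,t)$ of degree $2-\beta d$.

If $\beta\geq3$, this degree is negative, and (1) follows by induction. If $\beta\in\{1,2\}$, then $f$ is independent of $a$. We multiply $B$ by $\exp(f\q^d)$, which preserves all the properties above, and we continue. This proves (2).

If $\beta=0$, then $f=c\,(a,a)/2\hbar+f_0$, with $c\in\C$ and $f_0$ independent of $a$. On $\Pi_\nu$ we have
\[
\frac{(a_\nu,a_\nu)}{2\hbar}=\frac{(a,a)}{2\hbar}+|\nu| .
\]
Hence the transformation $B(\q)\mapsto e^{u(a,a)/2\hbar}B(\q e^u)$ preserves \eqref{eq:Zrec} for every $u\in\q\,\C[[\q]]$. It preserves the other properties as well, and these transformations form a group. Taking $u=c\q^d$ and multiplying by $\exp(f_0\q^d)$ removes $f$. Induction gives (3).
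\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence in (1) is Theorem~\ref{thm:exist}. Uniqueness follows from Theorems~\ref{thm:rigid} and~\ref{thm:exist}. Part (2) is Proposition~\ref{prop:ward}(3). Part (3) is Theorem~\ref{thm:AGT}(1), since $\beta\geq4$.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{thm:AGT} uses only the properties of $Z_R$ listed in Theorem~\ref{thm:geom}. Any other regularization of the Euler class integrals with these properties therefore gives the same function, up to the ambiguities in (2) and (3).
\end{rem}

\subsection{Examples}

Apart from fundamentals of $\mathrm{SU}(N)$ and vectors of $\mathrm{Spin}(2N)$, Theorem~\ref{thm:main} applies to the following representations. They are sums of minuscule representations, so $e_\nu$ is given by \eqref{eq:enu}.
\[
\begin{array}{c|c|c|c|c}
G&R&h&I(R)&k\\\hline
\mathrm{SU}(N)&\bigwedge^2\C^N&N&N-2&2\\
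\mathrm{Spin}(8)&\mathbf 8_v\oplus\mathbf 8_s&6&4&2\\
\mathrm{Spin}(10)&\mathbf{16}&8&4&4\\
\mathrm{Spin}(10)&\mathbf{16}\oplus\mathbf{10}&8&6&2\\
\mathrm{Spin}(12)&\mathbf{32}&10&8&2\\
E_6&\mathbf{27}&12&6&6\\
E_7&\mathbf{56}&18&12&6
\end{array}
\]

The operator $\sY^i_{n,d}$ vanishes for $dk>\Delta_i$. By Step 4 of the proof of Theorem~\ref{thm:exist}, it is determined by the terms of $\GG_R$ up to level $d$. So the first $\lfloor h/k\rfloor$ terms, which are fixed by their residues and their weight, determine the whole Airy structure. Topological recursion then gives all the remaining terms, and the graph expansion of the pairing gives $Z_{R\oplus R'}$.

For $E_6$ with the $\mathbf{27}$, label the generators by their weights $2,5,6,8,9,12$. An operator of weight $0$ cannot raise the level, so the Ward system reduces to
\[
\sW^{(p)}_1\GG_{\mathbf{27}}=\Lambda\,\sY_p\,\GG_{\mathbf{27}}\quad(p=6,8,9,12),\qquad
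\sW^{(12)}_2\GG_{\mathbf{27}}=c\,\Lambda^2\,\GG_{\mathbf{27}},
\]
and all other positive modes annihilate $\GG_{\mathbf{27}}$. Here $c$ is a constant, and $\sY_p$ is a polynomial of weight $p-6$ in the zero modes, $m$ and $t$. The $\sY_p$ are fixed by \eqref{eq:one}, in which $e_\nu$ is a product of six linear factors. This is a generalized Whittaker state in the sense of \cite{KT}. Its pairings with $\GG$ and with $\GG_{\mathbf{27}^*}$ are the partition functions of the $E_6$ theory with one and two flavours.

\end{document}
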